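\documentclass[11pt]{amsart}
\usepackage{lmodern}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\newcommand{\BC}{\mathbb{C}}
\newcommand{\BD}{\mathbb{D}}
\newcommand{\BE}{\mathbb{E}}
\newcommand{\BF}{\mathbb{F}}
\newcommand{\BH}{\mathbb{H}}
\newcommand{\BM}{\mathbb{M}}
\newcommand{\BP}{\mathbb{P}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CU}{\mathcal{U}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\ch}{\mathrm{ch}}
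\newcommand{\td}{\mathrm{td}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\fl}{\mathrm{fl}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\GL}{\mathrm{GL}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Res}{Res}

\begin{document}

\title[$\chi$-independence of the perverse graded ring]{$\chi$-independence of the perverse graded ring for the moduli of one-dimensional sheaves on del Pezzo surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the cohomology ring of the moduli space $M_{\beta,\chi}$ of one-dimensional sheaves on a del Pezzo surface becomes independent of $\chi$, and of the polarization, after passing to the associated graded of the perverse filtration. For the projective plane this is a conjecture of Kononov, Lim, Moreira and Pi. We also compute the common graded ring: its intersection numbers obey an explicit quadratic recursion in the curve class. The first intersection numbers that depend on $\chi$ are given by a sum of sawtooth functions.
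\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The ground field is $\BC$, and cohomology is taken with rational coefficients.

\subsection{Moduli of sheaves and $\chi$-independence.}
Let $S$ be a smooth del Pezzo surface with canonical class $K$, and let $H$ be an ample divisor. For a nonzero effective class $\beta$ we put
\[
d=H\cdot\beta,\qquad g=1+\tfrac12\beta\cdot(\beta+K),\qquad N=\tfrac12\beta\cdot(\beta-K).
\]
Let $\chi$ be coprime to $d$, and let $M_{\beta,\chi}$ be the moduli space of pure one-dimensional sheaves $F$ with $c_1(F)=\beta$ and $\chi(F)=\chi$ which are stable for the slope $\mu(F)=\chi(F)/(H\cdot c_1(F))$. It is a fine moduli space, smooth and projective of dimension $\beta^2+1=g+N$ when nonempty. If $H$ is a line in $S=\BP^2$, we write $M_{d,\chi}$.

For ample $\beta$, the support map $h\colon M_{\beta,\chi}\to|\beta|$ defines the perverse filtration
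\[
P_0\subset P_1\subset\cdots\subset P_{2g}=H^*(M_{\beta,\chi}).
\]
The dimensions of its graded pieces are the refined BPS invariants of the local surface, and they do not depend on $\chi$ \cite{Bou,MS,Yuan}. The cup product behaves differently. Lim, Moreira and Pi \cite{LMP} showed that the graded rings $H^*(M_{d,\chi})$ and $H^*(M_{d,\chi'})$ are isomorphic only when $\chi\equiv\pm\chi'$ modulo $d$. One is left with the question of whether BPS cohomology has any natural product that is independent of $\chi$. The expected answer is the following.

\begin{conj}[Kononov--Lim--Moreira--Pi; see {\cite[Section 0.6.2]{BMSY}}]\label{conj}
The cup product makes $\Gr^P H^*(M_{d,\chi})$ an algebra, and this algebra is the same for all $\chi$ coprime to $d$.
\end{conj}

The first assertion follows from the $P=C$ conjecture of \cite{KPS,KLMP}, which was recently proved by Zhao \cite{Zhao}. The second was checked in the first nontrivial case, $d=5$, by computing both rings \cite{KLMP}. Our main result proves it in all degrees and for all del Pezzo surfaces.

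\begin{thm}\label{main}
Let $\beta$ be an ample class on a del Pezzo surface $S$. There is a bigraded $\BQ$-algebra $\BH_\beta$, given explicitly by \eqref{ring} below and depending only on $S$ and $\beta$, such that
\[
\Gr^PH^*(M_{\beta,\chi})\simeq\BH_\beta
\]
for every polarization $H$ and every $\chi$ coprime to $H\cdot\beta$.
\end{thm}

\begin{cor}\label{cor}
Conjecture \ref{conj} holds. The isomorphism $\Gr^PH^*(M_{d,\chi})\simeq\Gr^PH^*(M_{d,\chi'})$ sends each normalized tautological class $c_k(j)\in\Gr^P_k$ of \cite{PS,LMP} to the class of the same name.
\end{cor}

By the Rees construction, the pairwise distinct rings of \cite{LMP} are therefore flat deformations of a single ring.

\subsection{Intersection numbers.}\label{sec:int}
We deduce Theorem \ref{main} from a computation of integrals. A flat family $\BF$ of one-dimensional sheaves on $T\times S$ has tautological classes
\begin{equation}\label{taut}
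p_k(\gamma)=k!\int_S\gamma\cdot\big[\ch(\BF)\,e^{-K/2}\big]_{k+1}\in H^*(T),\qquad k\geq0,\quad\gamma\in H^*(S).
\end{equation}
Let $\BD_\beta$ be the commutative algebra generated by symbols $p_k(\gamma)$, linear in $\gamma$, with the relations $p_0(1)=0$ and $p_0(\gamma)=\beta\cdot\gamma$ for $\gamma\in H^2(S)$. For $\gamma\in H^{2j}(S)$, the symbol $p_k(\gamma)$ has cohomological degree $2(k+j-1)$ and \emph{Chern degree} $k$. From now on, \emph{degree} means Chern degree.

The polynomials that are formally unchanged when $\BF$ is twisted by a line bundle on $T$ form a bigraded subalgebra $\BD^0_\beta$, which maps canonically to $H^*(M_{\beta,\chi})$. It contains
\[
L=p_0(\pt),\qquad\nu=p_1(1),\qquad\theta=\tfrac1d\,\nu\,p_1(H)-\tfrac12p_2(1).
\]
These give, respectively, the hyperplane class of $|\beta|$, the number $\chi$, and a relative theta class.

Two explicit operations enter the result. The first is a second order differential operator $\Delta$ on $\BD^0_\beta$ of degree $-2$, given in \eqref{laplacian}. The second is attached to a splitting $\beta=\beta_1+\beta_2$. We evaluate $a\in\BD^0_\beta$ on a direct sum $\BF_1e^z\oplus\BF_2$ to get a polynomial $a(z)$, with derivative $\dot a(z)$, and we apply to such polynomials a linear form $\sB_{\beta_1,\beta_2}$. This form, given in \eqref{bracket}, is a residue in $z$ followed by the forms $I_{\beta_1}$ and $I_{\beta_2}$ of the next theorem. Sums over splittings always run over ordered pairs of nonzero effective classes.

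\begin{thm}\label{recursion}
For each nonzero effective class $\beta$ there is a linear form $I_\beta\colon\BD^0_\beta\to\BQ$, supported in degree $2g$ and depending only on $S$ and $\beta$, with the following properties.
\begin{enumerate}
\item[(a)] For every $H$, every $\chi$ coprime to $H\cdot\beta$, and every $a\in\BD^0_\beta$ of degree at most $2g$,
\[
\int_{M_{\beta,\chi}}a=I_\beta(a).
\]
\item[(b)] For all $a,b\in\BD^0_\beta$,
\begin{equation}\label{green}
I_\beta(b\,\Delta a-a\,\Delta b)=\Omega_\beta(a,b)\coloneqq\frac14\sum_{\beta_1+\beta_2=\beta}\sB_{\beta_1,\beta_2}\big(\dot a(z)b(z)-a(z)\dot b(z)\big).
\end{equation}
\item[(c)] If $|\beta|$ has no smooth connected member, then $I_\beta=0$. Otherwise, for $a$ of degree $2g$,
\begin{equation}\label{explicit}
I_\beta(a)=\frac1{g!}\,[L^N]\,\Delta^ga-\sum_{j=1}^g\frac{(g-j)!}{j!\,g!}\,\Omega_\beta\big(\Delta^{j-1}a,\theta^j\big),
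\end{equation}
where $[L^N]$ takes the coefficient of $L^N$ in $\Delta^ga\in\BQ[L]$.
\end{enumerate}
\end{thm}

Since $\Omega_\beta$ involves only smaller classes, \eqref{explicit} computes every $I_\beta$ from the intersection form and the canonical class of $S$. The ring of Theorem \ref{main} is
\begin{equation}\label{ring}
\BH_\beta=\BD^0_\beta\big/\big\{a\mid I_\beta(ab)=0\text{ for all }b\in\BD^0_\beta\big\}.
\end{equation}

The dependence on $\chi$ begins in degree $2g+1$, and we determine it there. Write $\tilde a$ for the class obtained from $a$ by replacing $\ch(\BF)$ with $\ch(\BF)e^{-\chi H/d}$; on $\BP^2$ this is the normalization used in \cite{PS,LMP}. Let $\{y\}$ denote the fractional part of $y$.

\begin{thm}\label{firstorder}
For $\chi$ coprime to $d$ and $a\in\BD^0_\beta$ of degree $2g+1$,
\[
\int_{M_{\beta,\chi}}\tilde a=\frac12\sum_{\beta_1+\beta_2=\beta}\left(\Big\{\frac{\chi\,H\cdot\beta_2}{d}\Big\}-\frac12\right)\sB_{\beta_1,\beta_2}\big(a(z)\big).
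\]
\end{thm}

The same method gives an algorithm for the integrals of all higher degrees, and hence for the ring $H^*(M_{\beta,\chi})$ itself; see Remark \ref{all}.

\subsection{Structure of the proof.}
A Hecke modification is an inclusion $F'\subset F$ of colength one. It changes $\chi$ by one, but on reducible and non-reduced curves it does not preserve stability. We therefore interpolate between the two conditions ``$F$ is semistable'' and ``$F'$ is semistable''. At the two ends, integrals over the space of modifications are given by explicit operators on $\BD_\beta$ (Section \ref{sec:taut}). In between, they jump by products of integrals for smaller classes (Section \ref{sec:wc}).

The main point is a degree count. If the integrals for $\beta_1$ and $\beta_2$ vanish below degrees $2g_1$ and $2g_2$, then the jumps vanish up to and including degree $2g$. Requiring the modified point to lie on a divisor then gives $\chi$-independence. Letting it move over all of $S$ gives the vanishing below degree $2g$, which closes the induction, and its first nonzero jump is \eqref{green}. This is carried out in Section \ref{sec:proof}.

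Theorems \ref{recursion} and \ref{firstorder} do not use perverse sheaves. The preprint \cite{Zhao} is used once, to pass from Theorem \ref{recursion} to Theorem \ref{main} and its corollary.

\subsection{Relations to other works.}
Bae, Maulik, Shen and Yin \cite{BMSY} proved that the perverse graded ring of a family of fine compactified Jacobians of \emph{reduced} curves is independent of the stability condition, and called it the intrinsic cohomology ring. Their proof uses Fourier--Mukai duality, and they point out that it does not reach Conjecture \ref{conj} because of the non-reduced curves in $|\beta|$. Zhao's theorem yields multiplicativity and the $\chi$-independence of the dimensions of the Chern graded pieces, but it does not by itself compare the products. For bundles on curves, the Chern filtration and its top degree are studied in \cite{LMP2}.

Our tools have the following origins.
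\begin{itemize}
\item The description of Hecke operators on tautological classes by residues is in the spirit of \cite{Neg,MMSV}. The idea of extracting from them an $\mathfrak{sl}_2$-partner of $\theta$ is due to Hausel, Mellit, Minets and Schiffmann \cite{HMMS}. Hecke operators prove additive $\chi$-independence on symplectic surfaces in \cite{DHKSV}, and length one quotients also appear in \cite{Zhao}.
\item Master spaces go back to Thaddeus \cite{Tha}. The use of complete flags to make all walls simple is due to Mochizuki \cite{Moc} and was developed by Joyce \cite{Joy}. The form $\sB_{\beta_1,\beta_2}$ is modeled on Joyce's Lie bracket.
\item The algebra $\BD^0_\beta$ is the weight zero descendent algebra of \cite{BLM,KLMP}, except that we keep $\nu$ as a variable.
\end{itemize}

\section{Tautological classes and Hecke operators}\label{sec:taut}

\subsection{Tautological classes.}
We write $a(\BF)$ for the value of $a\in\BD_\beta$ on a family $\BF$. For $\delta\in H^*(S)$, let $\sR_\delta$ be the derivation of $\BD_\beta$ with
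\[
\sR_\delta\,p_k(\gamma)=k\,p_{k-1}(\delta\gamma),
\]
and put $\sR=\sR_1$. These derivations commute. Twisting $\BF$ by a line bundle on $T$ of class $z$ acts as $e^{z\sR}$, so by definition $\BD^0_\beta=\ker\sR$. Similarly, $\tilde a=e^{-(\chi/d)\sR_H}a$.

The element $u=p_1(H)/d$ satisfies $\sR u=1$. Hence $a\mapsto\sum_i(-u)^i\sR^ia/i!$ is a ring retraction onto $\BD^0_\beta$, and $\BD^0_\beta$ is generated by the elements
\[
\bar p_k(\gamma)=\sum_{i=0}^k\binom ki(-u)^i\,p_{k-i}(\gamma).
\]
Any other ample divisor may replace $H$ in the definition of $u$.

Let $C_kH^*(M_{\beta,\chi})$ be the image of the elements of $\BD^0_\beta$ of degree at most $k$. This is the Chern filtration of \cite{KLMP,Zhao}. Indeed, the normalized classes $c_k(\gamma)$ used there come from twisting $\ch(\BF)$ by $-u$, by a multiple of $L$, and by a class on $S$. So $k!\,c_k(\gamma)$ is $\bar p_k(\gamma)$ plus an element of $\BD^0_\beta$ of smaller degree. On $\BP^2$ one has precisely
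\begin{equation}\label{ckj}
k!\,c_k(j)=e^{-(\chi/d)\sR_H}\,\bar p_k(H^j).
\end{equation}

\begin{thm}[{\cite[Theorem 1.2]{Zhao}}]\label{PC}
If $\beta$ is ample and $\chi$ is coprime to $H\cdot\beta$, then $P_kH^*(M_{\beta,\chi})=C_kH^*(M_{\beta,\chi})$ for all $k$.
\end{thm}

Define $p_k\in\BD_\beta\otimes H^*(S)$ by $\int_Sp_k\gamma=p_k(\gamma)$. For $k\geq1$, let $\partial_k$ be the $H^*(S)$-linear derivation of $\BD_\beta\otimes H^*(S)$ with $\partial_k\,p_l(\gamma)=\delta_{kl}\,\gamma$. We set
\begin{equation}\label{laplacian}
\Delta=\frac12\int_S\Bigg(\sum_{k,l\geq1}kl\,p_{k+l-2}\,\partial_k\partial_l-\sum_{k\geq2}k\Big((k-1)Kp_{k-2}+\sum_{i+j=k-2}p_ip_j\Big)\partial_k\Bigg).
\end{equation}
Proposition \ref{hecke} will show that $\Delta$ commutes with $\sR$, so that it preserves $\BD^0_\beta$.

\begin{lem}\label{sl2}
We have $\Delta\theta=g$. For $a\in\BD^0_\beta$ of degree $k$,
\[
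\Delta(\theta a)\equiv\theta\,\Delta a+(g-k)\,a\pmod{\nu\,\BD^0_\beta}.
\]
\end{lem}

\begin{proof}
We have $\Delta(ab)=a\Delta b+b\Delta a+\Gamma(a,b)$, where $\Gamma(a,b)=\int_S\sum kl\,p_{k+l-2}\,\partial_ka\,\partial_lb$. For any $a\in\BD_\beta$ of degree $k$,
\[
\Gamma(\nu,a)=\sR a,\qquad\Gamma(u,a)=\tfrac1d\sR_Ha,\qquad\Gamma(p_2(1),a)=2ka.
\]
Moreover $\Delta\nu=\Delta u=0$ and $\Delta p_2(1)=-\beta\cdot(\beta+K)=2-2g$. Since $\theta=\nu u-\frac12p_2(1)$, we get $\Delta\theta=g$. If $\sR a=0$, we also get $\Gamma(\theta,a)=\frac1d\nu\,\sR_Ha-ka$.
\end{proof}

\subsection{Direct sums.}\label{sec:sums}
Fix a splitting $\beta=\beta_1+\beta_2$, with invariants $d_i$ and $g_i$, and put $m=\beta_1\cdot\beta_2$. Then
\begin{equation}\label{genus}
2g=2g_1+2g_2+2m-2.
\end{equation}
Let $z$ have degree $1$. The map $a\mapsto a(z)$ is the ring homomorphism
\[
\BD_\beta\to(\BD_{\beta_1}\otimes\BD_{\beta_2})[z],\qquad p_k(\gamma)\mapsto e^{z\sR}p_k(\gamma)\otimes1+1\otimes p_k(\gamma).
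\]
We call a Laurent series $f$ in $z^{-1}$ with coefficients in $\BD_{\beta_1}\otimes\BD_{\beta_2}$ \emph{balanced} if
\[
(\sR\otimes1)f=\dot f=-(1\otimes\sR)f.
\]
Products, inverses, derivatives and homogeneous parts of balanced series are balanced, and so is $a(z)$ for $a\in\BD^0_\beta$. If $f$ is balanced, its coefficient $\Res_zf$ of $z^{-1}$ lies in $\BD^0_{\beta_1}\otimes\BD^0_{\beta_2}$.

Using superscripts for the two tensor factors, put
\[
\Pi(z)=z^m\exp\Bigg(\sum_{n\geq1}\frac{(-1)^{n-1}}{n\,z^n}\sum_{i+j=n}(-1)^i\binom ni\int_Sp_j^{(1)}p_i^{(2)}\Bigg).
\]
This series is homogeneous of degree $m$. Below, $\RHom$ of two families includes the push-forward along $S$, and $e^z$ denotes the weight one character of $\BC^*$.

\begin{lem}\label{euler}
The equivariant Euler classes
\[
e_+=e\big(-\RHom(\BF_2,\BF_1)\,e^z\big),\qquad e_-=e\big(-\RHom(\BF_1,\BF_2)\,e^{-z}\big)
\]
are given by universal balanced series of degree at most $m$. Their parts of degree $m$ are $\Pi$ and $(-1)^m\Pi$, respectively.
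\end{lem}

\begin{proof}
By Grothendieck--Riemann--Roch, $-\RHom(\BF_2,\BF_1)$ has Chern character
\[
\ch_n=\sum_{i+j+l=n}\frac{(-1)^i}{i!\,j!}\int_Sp_j^{(1)}p_i^{(2)}\,\td_l(S),\qquad\ch_0=m.
\]
Thus $(\sR\otimes1)\ch_n=\ch_{n-1}=-(1\otimes\sR)\ch_n$. Also $\ch_n$ has degree at most $n$, with top part given by $l=0$. The claims for $e_+$ now follow from
\[
e_+=z^m\exp\sum_{n\geq1}(-1)^{n-1}(n-1)!\,\ch_nz^{-n}.
\]
For $e_-$, exchange the two factors and replace $z$ by $-z$.
\end{proof}

Once $I_{\beta_1}$ and $I_{\beta_2}$ are defined, we set, for balanced $f$,
\begin{equation}\label{bracket}
\sB_{\beta_1,\beta_2}(f)=(-1)^m\,(I_{\beta_1}\otimes I_{\beta_2})\Big(\Res_z\frac{f(z)}{\Pi(z)^2}\Big).
\end{equation}
For $a\in\BD^0_\beta$, exchanging $\beta_1$ and $\beta_2$ replaces $a(z)$ by $a(-z)$ and $\Pi(z)^2$ by $\Pi(-z)^2$. Hence, for $a,b\in\BD^0_\beta$,
\begin{equation}\label{sym}
\sB_{\beta_2,\beta_1}(a)=-\sB_{\beta_1,\beta_2}(a),\qquad\sB_{\beta_2,\beta_1}(\dot ab-a\dot b)=\sB_{\beta_1,\beta_2}(\dot ab-a\dot b),
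\end{equation}
where we omit the argument $z$.

\subsection{Hecke operators.}\label{sec:hecke}
Let $\BF$ be a flat family of pure one-dimensional sheaves of class $\beta$ over a smooth base $T$. Its length one quotients are parametrized by $\BP(\BF)=\operatorname{Proj}\operatorname{Sym}\BF$. This space has projections $\pi$ to $T$ and $x$ to $S$, and a universal sequence
\[
0\to\BF'\to\BF\to\CL\otimes\CO_x\to0,
\]
where $\CO_x$ is the structure sheaf of the graph of $x$ and $\CL=\CO(1)$.

By purity there is a locally free resolution $0\to U_1\to U_0\to\BF\to0$ on $T\times S$. It presents $\BP(\BF)$ as the zero locus of $U_1\to\CO(1)$ in $\BP(U_0)$, and so gives it a virtual class. The virtual tangent bundle relative to $T$ is
\begin{equation}\label{reltan}
x^*T_S+\RHom(\BF,\CL\otimes\CO_x)-\CO.
\end{equation}

\begin{prop}\label{hecke}
For $\gamma\in H^*(S)$ there is an operator $\sT_\gamma$ on $\BD_\beta$, commuting with $\sR$, such that
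\[
\pi_*\big(x^*\gamma\cdot a(\BF')\cap[\BP(\BF)]^\vir\big)=(\sT_\gamma a)(\BF).
\]
We have
\[
\sT_H=d-\sR_H+(\text{terms of degree}\leq-2),\qquad\sT_1=-\sR+\Delta+(\text{terms of degree}\leq-3).
\]
\end{prop}

\begin{proof}
Put $\xi=c_1(\CL)$ and
\[
\sG(y)=\sum_{k\geq0}p_k\,y^{-k-1},\qquad\sA(y)=\sum_{k\geq1}k\,y^{k-1}\partial_k.
\]
We have $\td(S)^{-1}e^{-K/2}=1+\tau$ with $\tau\in H^4(S)$. Riemann--Roch for the graph of $x$ gives
\[
p_k(\delta)(\BF')=p_k(\delta)(\BF)-k\,\xi^{k-1}x^*\delta-k(k-1)(k-2)\,\xi^{k-3}x^*(\tau\delta).
\]
So $a(\BF')$ is obtained by evaluating $\exp(-\sA(\xi)-\tau\sA''(\xi))\,a$ on $\BF$.

The push-forward of a polynomial $f(\xi)$ to $T\times S$ is the residue of $f(y)$ times the ratio of the characteristic polynomials of $U_1$ and $U_0$. That ratio is
\[
\exp\sum_{n\geq1}(n-1)!\,\ch_n(\BF)\,y^{-n}=\exp\sG(y-K/2).
\]
We may therefore take
\[
\sT_\gamma=\Res_y\int_S\gamma\cdot\exp\big(\sG(y-K/2)\big)\exp\big(-\sA(y)-\tau\sA''(y)\big).
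\]
Since $[\sR,\sG]=-\sG'$ and $[\sR,\sA]=-\sA'$, the commutator of $\sR$ with the integrand is a derivative in $y$. It has no residue, so $[\sR,\sT_\gamma]=0$.

Give $y$ degree $1$. Then $\sG$ and $\sA$ have degree $-1$, and $\Res_y$ has degree $1$. The parts of $\sT_\gamma$ of degrees $0,-1,-2$ come from
\[
\sG,\qquad-\sG\sA,\qquad\tfrac12\big(\sG\sA^2-\sG^2\sA+K\sG'\sA\big),
\]
as the other terms of these degrees have no residue. The first two give $p_0(\gamma)$ and $-\sR_\gamma$. For $\gamma=1$, the third gives \eqref{laplacian}.
\end{proof}

The duality $F^\dagger=\mathcal{E}xt^1(F,\omega_S)$ is an involution on flat families of pure one-dimensional sheaves. The factor $e^{-K/2}$ in \eqref{taut} was chosen so that
\begin{equation}\label{dual}
a(\BF^\dagger)=(\sigma a)(\BF),\qquad\sigma=(-1)^{\deg}.
\end{equation}
Duality turns $F'\subset F$ into $F^\dagger\subset F'^\dagger$, with the same point $x$. So the modifications with prescribed $\BF'$ are parametrized by $\BP(\BF'^\dagger)$. On this space, $x^*\gamma\cdot b(\BF)$ pushes forward to $(\sT^\dagger_\gamma b)(\BF')$, where
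\begin{equation}\label{dualhecke}
\sT^\dagger_\gamma=\sigma\sT_\gamma\sigma,\qquad\sT^\dagger_H=d+\sR_H+\cdots,\qquad\sT^\dagger_1=\sR+\Delta+\cdots.
\end{equation}

\section{Wall-crossing for Hecke modifications}\label{sec:wc}

\subsection{Stability.}
An \emph{object} is a pair $E=(F'\subset F)$, where $F$ is pure one-dimensional and $F/F'$ has length $\varepsilon\in\{0,1\}$. Its \emph{type} is $(\beta,\chi,\varepsilon)=(c_1(F),\chi(F),\varepsilon)$. Objects with $\varepsilon=0$ are just sheaves. A \emph{subobject} is a pair $(A\cap F'\subset A)$ with $A\subset F$ saturated; the quotient is again an object.

For rational $t\in[0,1]$ we define $t$-semistability by the slope
\[
\mu_t(E)=\frac{\chi-t\varepsilon}{d}.
\]
For $t=0$ it means that $F$ is semistable, and for $t=1$ that $F'$ is semistable. Duality exchanges $t$ and $1-t$.

\begin{lem}\label{git}
The stack of $t$-semistable objects of a fixed type is a quotient $[X/\GL(W)]$, where $X$ is projective over a $\GL(W)$-scheme $Q$ that has a projective good quotient. The one-parameter subgroups along which the image of $E\in X$ has a limit in $Q$ come from filtrations of $E$ by subobjects of slope $\mu_t(E)$. The limit in $X$ is the associated graded object.
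\end{lem}

\begin{proof}
For $\varepsilon=0$, take for $X=Q$ the usual open subset of a Quot scheme \cite{Sim}. For $\varepsilon=1$ and $t=0$, take $X=\BP(\BF)$ over this $Q$. The case $t=1$ is dual.

Let $\varepsilon=1$ and $t=n_1/(n_0+n_1)$ with $n_0,n_1>0$. On $S\times S$, viewed as a family over the first factor, let $\Lambda$ be the algebra of square matrices of size $n_0+n_1$ whose lower left $n_1\times n_0$ block has entries in the ideal of the diagonal. Over $x\in S$, a $\Lambda$-module is a sheaf $F^{n_0}\oplus F'^{n_1}$ with maps $F'\to F$ and $\mathfrak m_x\otimes F\to F'$ whose composites are the multiplication maps.

Suppose the module is pure and $\chi(F)-\chi(F')=1$. The map $F'\to F$ is an isomorphism away from $x$, hence injective, and its cokernel is $\CO_x$. Conversely, such an inclusion determines the second map. Both statements hold in flat families, since a fiberwise injective map has flat cokernel. The slope of $F^{n_0}\oplus F'^{n_1}$ is $\mu_t(E)$, and its saturated submodules are the subobjects of $E$. So our stack is open and closed in the stack of semistable $\Lambda$-modules.

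Simpson \cite[Theorem 4.7]{Sim} presents the latter stack, for a fixed Hilbert polynomial, as $[Q/\GL(W)]$ with a quasi-projective good quotient. We take $X=Q$. The quotient is proper by Langton's theorem. Indeed, since $\Lambda$ is coherent, a module over the generic point of a discrete valuation ring has a coherent flat extension. The proof of \cite[Theorem 2.B.1]{HL} then applies with $\Lambda$-submodules in place of subsheaves, because Quot schemes of $\Lambda$-modules are closed in ordinary Quot schemes.

In all cases a limit in the Quot scheme is the associated graded of a filtration. It is semistable exactly when all graded pieces are semistable of the same slope.
\end{proof}

For $\varepsilon=0$ the stack is smooth, with tangent class $-\RHom(\BF,\BF)$. For $\varepsilon=1$ we have the following.

\begin{lem}\label{obs}
The stack of $t$-semistable objects of type $(\beta,\chi,1)$ is the zero locus of a section of a vector bundle on a smooth stack, with virtual tangent class
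\begin{equation}\label{tan}
-\RHom(\BF,\BF')+x^*T_S-\CO.
\end{equation}
\end{lem}

\begin{proof}
Assume first that $t<1$. Suppose that a map $F\to F\otimes\omega_S$ has nonzero image $Z$, and put $\lambda=\mu_t(E)\,H\cdot c_1(Z)$. As $Z$ is a pure quotient of $F$, we have $\chi(Z)\geq\lambda$. As $Z\otimes\omega_S^{-1}$ is a subsheaf of $F$, we have $\chi(Z)-K\cdot c_1(Z)\leq\lambda+t$. This gives $1\leq-K\cdot c_1(Z)\leq t$, a contradiction. Thus $\Ext^2(F,F)=0$.

Our stack is therefore open in $\BP(\BF)$ over a smooth open substack, of finite type, of the stack of pure sheaves. Adding $-\RHom(\BF,\BF)$ to \eqref{reltan} gives \eqref{tan}. For $t=1$ we use the dual presentation, and \eqref{tan} is invariant under duality.
\end{proof}

By Siebert's formula \cite[Theorem 4.6]{Sie}, the virtual class of a projective scheme with a perfect obstruction theory depends only on the scheme and on the $K$-class of the virtual tangent bundle. All comparisons of virtual classes below are made in this way.

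\subsection{Flags.}
Classes with strictly semistable sheaves occur in the wall-crossing even if we start with coprime $(d,\chi)$. We handle them by adding flags.

Fix an ample smooth connected curve $D\subset S$ whose $H$-degree exceeds that of all classes under consideration. It is not contained in any of their supports. Put
\[
V(E)=H^0(F|_D)\quad\text{if }t<1,\qquad V(E)=H^0(F'|_D)\quad\text{if }t=1.
\]
The functor $V$ is exact, and in families it is a vector bundle of rank $r=D\cdot\beta>0$.

A \emph{flagged object} is an object with a complete flag $V_1\subset\cdots\subset V_r=V(E)$. Its index set is $\{1,\dots,r\}$, together with $0$ if $\varepsilon=1$. We put $\CL_i=V_i/V_{i-1}$ and $\CL_0=\CL$. For a subobject $A$, let $J(A)$ consist of the indices $i\geq1$ at which $V(A)\cap V_i$ jumps, together with $0$ if $\varepsilon(A)=1$.

A \emph{weight} is a rational vector $w=(w_i)$ on the index set, with sum zero and $w_1>\cdots>w_r$. When $\varepsilon=1$ we also require $w_0<0$ if $t=0$, and $w_0>0$ if $t=1$. Write $w(J)=\sum_{i\in J}w_i$. We call $w$ \emph{generic} if $w(J)\neq0$ whenever $J$ and its complement both meet $\{1,\dots,r\}$. A flagged object is \emph{$(t,w)$-semistable} if it is $t$-semistable and
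\[
w(J(A))\leq0\qquad\text{for all subobjects $A$ with }\mu_t(A)=\mu_t(E).
\]

This is a GIT condition. On the flag bundle over the scheme $X$ of Lemma \ref{git}, consider the $\BQ$-line bundle $\bigotimes\CL_i^{-w_i}$. The conditions on $w$ say that scalars act trivially on it, and that it is ample over $Q$ after a twist from $S$. By the relative Hilbert--Mumford criterion \cite{GHH}, semistability is tested on the one-parameter subgroups that have a limit in $Q$. The weight of the corresponding filtration is a positive combination of the numbers $-w(J(A))$, where $A$ runs over its steps. So the $(t,w)$-semistable locus has a projective good quotient.

For generic $w$ all semistable points are stable. Their automorphisms are scalars, because automorphism groups are unit groups of algebras and hence connected. The quotient $M$ is then a projective scheme with a universal family, normalized by $\CL_1=\CO$. It is smooth if $\varepsilon=0$, and it has a virtual class by Lemma \ref{obs} if $\varepsilon=1$.

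Let $T_\fl$ be the relative tangent bundle of the flag bundle. For $\varepsilon=0$ we define
\[
\langle a\rangle_{\beta,\chi,w}=\frac1{r!}\int_Ma(\BF)\,e(T_\fl),\qquad a\in\BD^0_\beta.
\]
If $\chi$ is coprime to $d$, then $M$ is a flag bundle over $M_{\beta,\chi}$, and
\begin{equation}\label{coprime}
\langle a\rangle_{\beta,\chi,w}=\int_{M_{\beta,\chi}}a.
\end{equation}

For $\varepsilon=1$ we use the algebra $\BE_\beta=\BD_\beta\otimes\BD_\beta$, where $a\otimes b$ stands for $a(\BF')\,b(\BF)$. We let $\sR$ act on it as a derivation on both factors, with kernel $\BE^0_\beta$. We write $\sR'$ for the action on the first factor alone, and we put $(a\otimes b)^\flat=ab$. Define
\[
\langle c\rangle^\gamma_{\beta,\chi,t,w}=\frac1{r!}\int_{[M]^\vir}x^*\gamma\cdot c(\BF',\BF)\,e(T_\fl),\qquad c\in\BE^0_\beta,\quad\gamma\in\{1,H\}.
\]

\subsection{Crossing one wall.}
Let $v\in\BQ^r$ be a weight for $\varepsilon=0$. We call it \emph{general} if the averages $v(J)/|J|$, for nonempty proper subsets $J\subset\{1,\dots,r\}$, are nonzero and pairwise distinct. For general $v$, consider the line
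\[
v_s=\big(s,\;v_1-s/r,\;\dots,\;v_r-s/r\big),
\]
with $s<0$ if $t=0$, and $s>0$ if $t=1$. These are weights for $\varepsilon=1$. The number $v_s(J\cup\{0\})$ increases with $s$ and vanishes at
\[
s_J=r\,v(J^c)/|J^c|,\qquad J^c=\{1,\dots,r\}\setminus J.
\]
The $s_J$ are distinct, and $s_J<0$ exactly when $v(J)>0$. At $s=s_J$, the restrictions $w^1$ and $w^2$ of $v_s$ to $J\cup\{0\}$ and to $J^c$ are generic weights.

For $c=a\otimes b\in\BE_\beta$, let $c(z)\in(\BE_{\beta_1}\otimes\BD_{\beta_2})[z]$ be the product of $a(z)$ in the variables of $(\BF'_1,\BF_2)$ and $b(z)$ in the variables of $(\BF_1,\BF_2)$. Likewise, we take the series $e_+$ of Lemma \ref{euler} in the variables of $(\BF_1',\BF_2)$, and $e_-$ in those of $(\BF_1,\BF_2)$. For $c\in\BE^0_\beta$, the series $c(z)/(e_+e_-)$ is balanced. A \emph{wall term} of class $(\beta_1,\beta_2)$ is a number of the form
\begin{equation}\label{wallterm}
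\Big(\langle-\rangle^\gamma_{\beta_1,\chi_1,t,w^1}\otimes\langle-\rangle_{\beta_2,\chi_2,w^2}\Big)\Big(\Res_z\frac{c(z)}{e_+e_-}\Big).
\end{equation}

\begin{prop}\label{onewall}
As $s$ decreases through $s_J$, the invariant $\langle c\rangle^\gamma_{\beta,\chi,t,v_s}$ increases by $\binom r{|J|}^{-1}$ times the sum of the wall terms \eqref{wallterm}. The sum is over all decompositions
\[
(\beta,\chi,1)=(\beta_1,\chi_1,1)+(\beta_2,\chi_2,0)
\]
into types of equal slope $\mu_t$ with $D\cdot\beta_1=|J|$.
\end{prop}

\begin{proof}
Let $\CU$ be the stack of $(t,v_{s_J})$-semistable flagged objects, modulo scalars. A strictly semistable point of $\CU$ is an extension, in either order, of a $w^1$-stable flagged object $E_1$ and a $w^2$-stable flagged sheaf $E_2$, with types as in the statement. The only nontrivial stabilizers are the groups $\BC^*$ at the direct sums $E_1\oplus E_2$.

Let $M_+$ and $M_-$ be the moduli spaces for $s$ slightly below and slightly above $s_J$. Then $M_+\subset\CU$ consists of the objects with no subobject $E_2$, and $M_-$ of those with no subobject $E_1$.

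Choose $i\in J$ and $j\in J^c$, and put $\ell=\CL_i\otimes\CL_j^{-1}$. The stabilizers act on $\ell$ with weight one. Consider the $\BP^1$-bundle over $\CU$ of lines $[y_0:y_1]$ in $\CO\oplus\ell\,e^{-z}$, linearized by its relative tangent bundle. A nontrivial filtration with limit in $\CU$ has exactly two graded pieces and acts on $\ell$ with nonzero weight. It thus destabilizes exactly the repelling point of the fiber. Hence there are no strictly semistable points, and the stable locus is
\[
\BM=\big\{(E,[y_0:y_1])\mid E\in M_+\text{ if }y_1=0,\ \ E\in M_-\text{ if }y_0=0\big\}.
\]
Its stabilizers are trivial, so $\BM$ is a projective scheme. It carries a $\BC^*$-action through $e^{-z}$, and Lemma \ref{obs} gives it an equivariant perfect obstruction theory.

The fixed locus of $\BM$ has three parts. The first two are $M_+$ and $M_-$, with normal bundles $\ell\,e^{-z}$ and $\ell^{-1}e^z$. On the third, $y_1/y_0$ trivializes $\ell\,e^{-z}$, and the universal flagged object splits into weight spaces as $E_1e^z\oplus E_2$. So this part is the disjoint union of the products $M_1\times M_2$ of the moduli spaces of $E_1$ and $E_2$.

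By \eqref{tan}, the fixed part of the virtual tangent bundle on $M_1\times M_2$ is the sum of the virtual tangent bundles of the factors. Its moving part is
\[
-\RHom(\BF_2,\BF'_1)\,e^z-\RHom(\BF_1,\BF_2)\,e^{-z}+\mathcal N_\fl,
\]
where $\mathcal N_\fl$ is defined by $T_\fl=T_{\fl,1}+T_{\fl,2}+\mathcal N_\fl$.

Apply virtual localization \cite{GP} to $\omega=x^*\gamma\cdot c\cdot e(T_\fl)$. The equivariant integral over $\BM$ is a polynomial in $z$, so the residues of the fixed contributions add up to zero. The factor $e(\mathcal N_\fl)$ cancels, and we obtain
\[
\int_{[M_+]^\vir}\omega-\int_{[M_-]^\vir}\omega=\sum\int_{[M_1]^\vir\times M_2}x^*\gamma\cdot e(T_{\fl,1})\,e(T_{\fl,2})\,\Res_z\frac{c(z)}{e_+e_-}.
\]
Dividing by $r!$ gives the result.
\end{proof}

\subsection{From $\chi$ to $\chi-1$.}
For a splitting $\beta=\beta_1+\beta_2$ and a generic weight $w\in\BQ^r$, let $f$ be the proportion of the subsets $J\subset\{1,\dots,r\}$ of size $D\cdot\beta_1$ that satisfy $w(J)>0$. Put
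\[
\psi_{12}(\chi,w)=\begin{cases}\{\chi d_2/d\}-\frac12&\text{if }\chi d_2/d\notin\BZ,\\[2pt]\frac12-f&\text{if }\chi d_2/d\in\BZ.\end{cases}
\]
We write $\psi_{21}$ for the same quantity with $\beta_1$ and $\beta_2$ exchanged. Then $\psi_{21}=-\psi_{12}$.

\begin{prop}\label{chain}
Let $w,w'\in\BQ^r$ be generic weights, and let $c=\sum a_i\otimes b_i\in\BE^0_\beta$.
\begin{enumerate}
\item[(a)] The difference
\[
\Big\langle\sum a_i\cdot\sT^\dagger_\gamma b_i\Big\rangle_{\beta,\chi-1,w'}-\Big\langle\sum\sT_\gamma a_i\cdot b_i\Big\rangle_{\beta,\chi,w}
\]
is a linear combination of wall terms. The coefficients of the terms of class $(\beta_1,\beta_2)$ add up to
\[
n_{12}=\frac{d_2}d-\psi_{12}(\chi,w)+\psi_{12}(\chi-1,w').
\]
In particular, $n_{12}+n_{21}=1$.
\item[(b)] Every invariant $\langle c\rangle^\gamma_{\beta,\chi,t,w''}$ differs from $\langle\sum\sT_\gamma a_i\cdot b_i\rangle_{\beta,\chi,w}$ by a linear combination of wall terms.
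\end{enumerate}
\end{prop}

\begin{proof}
Let $E$ have type $(\beta,\chi,1)$, and let $A$ be a nonzero proper subobject. The function $\mu_t(A)-\mu_t(E)$ is affine in $t$. It is strictly increasing if $\varepsilon(A)=0$ and strictly decreasing if $\varepsilon(A)=1$. It can vanish only if $(\chi-t)d_2/d\in\BZ$ for some integer $0<d_2<d$. List these values of $t$, together with the endpoints, as $0=t_0<\cdots<t_n=1$.

On each interval $(t_i,t_{i+1})$ there is a single moduli space of $t$-stable objects. The flagged moduli space is a flag bundle over it in three situations: for $t$ in the interval and any weight, for $(t_i,v_s)$ with $s\ll0$, and for $(t_{i+1},v_s)$ with $s\gg0$. All three have the same invariants.

Choose a general $v$ at each $t_i$, and let $s$ decrease through its range for $i=0,\dots,n$ in turn. This gives a chain of wall-crossings as in Proposition \ref{onewall}. After a small perturbation of $w$ and $w'$, we may take $v=w$ at $t=0$ and $v=w'$ at $t=1$.

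The chain starts at $t=0$ with $s$ small and negative. There, semistability means that the flagged sheaf $F$ is $w$-stable, so the moduli space is $\BP(\BF)$. The chain ends at $t=1$ with $s$ small and positive, where the moduli space is $\BP(\BF'^\dagger)$ over the space of $w'$-stable flagged sheaves $F'$. Proposition \ref{hecke} and \eqref{dualhecke} evaluate the invariants at the two ends. This proves the first claim of (a). Up to a small perturbation, any generic $w''$ lies on some line $v_s$, which proves (b).

It remains to add up the coefficients. Each integer $\chi_2$ with
\[
(\chi-1)d_2/d\leq\chi_2\leq\chi d_2/d
\]
determines one value of $t$ at which the two slopes agree. If $0<t<1$, all subsets $J$ of size $D\cdot\beta_1$ are crossed, with total coefficient $1$. If $t=0$, we cross those with $w(J)>0$. If $t=1$, we cross those with $w'(J)<0$. In each case, and also when there is no such $\chi_2$, the total is $n_{12}$.
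\end{proof}

\section{Leading terms and proofs of the main results}\label{sec:proof}

\subsection{The induction.}
We first prove a statement about all the flagged invariants at once.

\begin{prop}\label{induction}
For each nonzero effective $\beta$ there is a linear form $I_\beta$ on $\BD^0_\beta$, supported in degree $2g$, such that for all $\chi$, all $t$ and all generic weights,
\begin{align}
\langle a\rangle_{\beta,\chi,w}&=I_\beta(a)&&\text{if }\deg a\leq2g,\label{A}\\
\langle c\rangle^H_{\beta,\chi,t,w}&=d\,I_\beta(c^\flat)&&\text{if }\deg c\leq2g,\label{B}\\
\langle c\rangle^1_{\beta,\chi,t,w}&=-I_\beta\big((\sR'c)^\flat\big)&&\text{if }\deg c\leq2g+1.\label{C}
\end{align}
\end{prop}

Negative values of $g$ are allowed, and then $I_\beta=0$. We argue by induction on $d$, so we assume the proposition for both parts of every splitting of $\beta$.

\subsubsection*{Step 1: the wall terms}
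Let $c\in\BE^0_\beta$ have degree $k$. By Lemma \ref{euler} and \eqref{genus}, the residue in \eqref{wallterm} has degree at most
\[
k-2m+1=2g_1+2g_2+(k-2g-1).
\]
By induction, the second form in \eqref{wallterm} vanishes below degree $2g_2$. The first vanishes below degree $2g_1$ if $\gamma=H$, and below degree $2g_1+1$ if $\gamma=1$. Therefore
\begin{equation}\label{vanish}
\text{wall terms vanish if $\gamma=H$ and $k\leq2g$, or if $\gamma=1$ and $k\leq2g+1$.}
\end{equation}

In the next degree only the top parts of $e_\pm$ contribute, and the result does not depend on $\chi_1,\chi_2,t$ or the weights. For $\gamma=H$ and $k=2g+1$, formula \eqref{B} shows that every wall term of class $(\beta_1,\beta_2)$ equals
\begin{equation}\label{wallH}
d_1\,\sB_{\beta_1,\beta_2}\big(c^\flat(z)\big).
\end{equation}

Now let $\gamma=1$ and $k=2g+2$, with $c=a\otimes b$ and $a,b\in\BD^0_\beta$. The variables of $\BF'_1$ occur only in the factor $a(z)/e_+$. This factor is balanced, so $\sR'$ acts on it as $\partial_z$. By \eqref{C}, every wall term of class $(\beta_1,\beta_2)$ equals
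\begin{equation}\label{wall1}
-(-1)^m(I_{\beta_1}\otimes I_{\beta_2})\Res_z\Big(\partial_z\Big(\frac a\Pi\Big)\cdot\frac b\Pi\Big)=-\frac12\,\sB_{\beta_1,\beta_2}(\dot ab-a\dot b).
\end{equation}
For the last equality we subtracted $\frac12\partial_z(ab/\Pi^2)$, which has no residue.

\subsubsection*{Step 2: the lowest nonzero part is independent of $\chi$}
If all the forms $\langle-\rangle_{\beta,\chi,w}$ vanish in degrees at most $2g$, then \eqref{A} holds with $I_\beta=0$. Otherwise, let $k\leq2g$ be the lowest degree in which one of them is nonzero.

Apply Proposition \ref{chain}(a) with $\gamma=H$ and $c=a\otimes1$, where $a\in\BD^0_\beta$ has degree $k$. By \eqref{vanish} and the minimality of $k$, it reads
\[
d\,\langle a\rangle_{\beta,\chi-1,w'}=\langle\sT_Ha\rangle_{\beta,\chi,w}=d\,\langle a\rangle_{\beta,\chi,w}.
\]
So all these forms have the same part $\varphi\neq0$ in degree $k$. Since $\nu$ evaluates to a constant, $\varphi$ vanishes on $\nu\,\BD^0_\beta$.

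\subsubsection*{Step 3: the lowest degree is $2g$}
Duality gives $M_{\beta,1}\simeq M_{\beta,-1}$. By \eqref{dual} and \eqref{coprime}, $\varphi=(-1)^k\varphi$, so $k$ is even.

Suppose that $k\leq2g-2$. Let $a,b\in\BD^0_\beta$ have degrees adding up to $k+2$, and apply Proposition \ref{chain}(a) with $\gamma=1$ and $c=a\otimes b$. The wall terms vanish by \eqref{vanish}. On $\BD^0_\beta$, both $\sT_1$ and $\sT_1^\dagger$ have leading term $\Delta$. Hence
\[
\varphi(b\,\Delta a)=\varphi(a\,\Delta b).
\]
Now let $a$ have degree $k$. The pair $(\theta a,1)$ gives $\varphi(\Delta(\theta a))=0$, and the pair $(a,\theta)$ gives $\varphi(\theta\Delta a)=g\,\varphi(a)$. By Lemma \ref{sl2},
\[
0=\varphi(\theta\,\Delta a)+(g-k)\,\varphi(a)=(2g-k)\,\varphi(a).
\]
This contradicts $\varphi\neq0$. So $k=2g$, and \eqref{A} holds with $I_\beta=\varphi$.

Finally, \eqref{B} and \eqref{C} follow from Proposition \ref{chain}(b), the vanishing \eqref{vanish}, the expansions in Proposition \ref{hecke}, and \eqref{A}. This proves Proposition \ref{induction}.\qed

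\subsection{Proof of Theorem \ref{recursion}.}
Part (a) follows from \eqref{A} and \eqref{coprime}. Taking $\chi=1$ shows that $I_\beta$ does not depend on $D$, and that it is supported in cohomological degree $2(\beta^2+1)$. To compare two polarizations, use the same $D$ for both and take $\chi=0$ in \eqref{A}. A sheaf with $\chi=0$ is semistable exactly when all its subsheaves have $\chi\leq0$, so the flagged moduli spaces do not involve $H$. Thus $I_\beta$ does not depend on $H$.

For (b), both sides vanish unless $\deg a+\deg b=2g+2$. In that case, Proposition \ref{chain}(a) with $\gamma=1$, together with \eqref{A} and \eqref{wall1}, gives
\[
I_\beta(a\,\Delta b)-I_\beta(b\,\Delta a)=-\frac12\sum_{\beta_1+\beta_2=\beta}n_{12}\,\sB_{\beta_1,\beta_2}(\dot ab-a\dot b).
\]
By \eqref{sym} we may replace $n_{12}$ with $\frac12(n_{12}+n_{21})=\frac12$. This is \eqref{green}.

For (c), suppose first that $I_\beta\neq0$. Then $g\geq0$ and there is a sheaf $F\in M_{\beta,1}$. We show that $|\beta|$ has a smooth connected member.

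If $\beta$ is not nef, there is a $(-1)$-curve $C$ with $\beta\cdot C<0$. Let $n$ be minimal with $\mu(\CO_C(n))>\mu(F)$. Then $\Hom(\CO_C(n),F)=0$, while $\chi(\CO_C(n),F)=-\beta\cdot C>0$. Serre duality gives a nonzero map $F\to\CO_C(n-1)$. By stability it is an isomorphism, so $\beta=C$.

If $\beta$ is nef, we use the standard description of nef classes on del Pezzo surfaces; see \cite{Har}. The general member of $|\beta|$ is smooth and connected unless $\beta$ is $n\geq2$ times the fiber of a conic bundle. In that case $g=1-n<0$, which we have excluded.

Now suppose that $|\beta|$ contains a smooth connected curve $C$. Then $H^1(\CO_C(C))=0$, so $|\beta|\simeq\BP^N$. The general fiber of $h\colon M_{\beta,1}\to|\beta|$ is the Picard variety of such a curve. Let $\zeta$ be the $H^1\otimes H^1$ component of the class of a Poincar\'e bundle. On this fiber, $\theta=-\frac12\bar p_2(1)$ restricts to $-\frac12\int_C\zeta^2$, which is the theta class. Hence
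\begin{equation}\label{initial}
I_\beta(\theta^gL^N)=g!.
\end{equation}

The form $I_\beta$ vanishes on $\nu\,\BD^0_\beta$, and Lemma \ref{sl2} gives $\Delta\theta^j\equiv j(g-j+1)\theta^{j-1}$ modulo this ideal. For $a$ of degree $2g$, put $X_j=I_\beta(\theta^j\Delta^ja)$. Applying \eqref{green} to the pair $(\Delta^{j-1}a,\theta^j)$, we find
\[
j(g-j+1)\,X_{j-1}=X_j-\Omega_\beta(\Delta^{j-1}a,\theta^j),\qquad1\leq j\leq g.
\]
By \eqref{initial}, $X_g=g!\,[L^N]\Delta^ga$. Solving for $X_0$ gives \eqref{explicit}.\qed

\subsection{Proof of Theorem \ref{main}.}
By Theorem \ref{PC}, evaluation induces a surjection of bigraded algebras
\[
\BD^0_\beta\twoheadrightarrow\Gr^CH^*(M_{\beta,\chi})=\Gr^PH^*(M_{\beta,\chi}).
\]
The perverse filtration is self-dual for the Poincar\'e pairing \cite{dCM}, that is, $P_{k-1}=(P_{2g-k})^\perp$. So an element $a$ of degree $k$ lies in the kernel exactly when
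\[
\int_{M_{\beta,\chi}}ab=0\qquad\text{for all $b\in\BD^0_\beta$ of degree at most }2g-k.
\]
By Theorem \ref{recursion}(a), this says that $I_\beta(ab)=0$ for all $b$. The kernel is therefore the ideal in \eqref{ring}, which involves neither $\chi$ nor $H$.

On $\BP^2$, formula \eqref{ckj} shows that $c_k(j)\in\Gr^P_k$ is the image of $\bar p_k(H^j)/k!$ for every $\chi$. This proves Corollary \ref{cor}.\qed

\subsection{Proof of Theorem \ref{firstorder}.}
Let $a\in\BD^0_\beta$ have degree $2g+1$, and write $\sB_{12}=\sB_{\beta_1,\beta_2}(a(z))$. Apply Proposition \ref{chain}(a) with $\gamma=H$ and $c=1\otimes a$. By \eqref{dualhecke} and \eqref{wallH},
\[
d\,\langle a\rangle_{\beta,\chi-1,w'}+I_\beta(\sR_Ha)-d\,\langle a\rangle_{\beta,\chi,w}=\sum n_{12}\,d_1\,\sB_{12}.
\]
Since $\sB_{21}=-\sB_{12}$ and $n_{21}=1-n_{12}$, the right side equals
\[
\frac12\sum(d\,n_{12}-d_2)\,\sB_{12}=\frac d2\sum\big(\psi_{12}(\chi-1,w')-\psi_{12}(\chi,w)\big)\sB_{12}.
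\]
It follows that the number
\[
\langle a\rangle_{\beta,\chi,w}-\frac\chi d\,I_\beta(\sR_Ha)-\frac12\sum\psi_{12}(\chi,w)\,\sB_{12}
\]
is independent of $\chi$ and $w$. Each of its three terms changes sign when $\chi=1$ is replaced by $\chi=-1$; for the first term this follows from \eqref{dual}. So the number is zero. For $\chi$ coprime to $d$, the first two terms add up to $\int_{M_{\beta,\chi}}\tilde a$, and $\chi d_2/d$ is never an integer.\qed

\begin{rmk}\label{all}
Proposition \ref{chain} determines the integrals in all degrees. With $\gamma=1$ and $c=a\otimes1$, it expresses $\langle\Delta a\rangle_{\beta,\chi,w}$ through integrals of lower degree and invariants of smaller classes. The invariants with $\varepsilon=1$ then follow from part (b). So it is enough to see that $\Delta\BD^0_\beta+\nu\,\BD^0_\beta$ contains every element of $\BD^0_\beta$ of degree $k>2g$.

Let $b\in\BD^0_\beta$ have degree $k-2j$. Lemma \ref{sl2} gives
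\[
\Delta(\theta^{j+1}b)\equiv\theta^{j+1}\Delta b+(j+1)(g-k+j)\,\theta^jb\pmod{\nu\,\BD^0_\beta},
\]
and $g-k+j<0$ for $j\leq k/2$. Descending induction on $j$ proves the claim. Tautological classes generate $H^*(M_{\beta,\chi})$ \cite{Mar}, so by Poincar\'e duality these integrals determine the ring.
\end{rmk}

\begin{ex}
Let $S=\BP^2$. From \eqref{laplacian} one finds
\[
\Delta\bar p_2(H)=-\frac{(d-1)(2d-1)}d\,L,\qquad\Delta\big(\bar p_1(\pt)^2\big)=\frac{L^3}{d^2}.
\]
For $d=2$, take $a=\bar p_2(H)L^4$ and $b=1$. Then \eqref{green} becomes
\[
-\frac32\int_{\BP^5}L^5=-\frac14\int_{\BP^2\times\BP^2}(L_1+L_2)^4,
\]
and both sides are $-\frac32$. In particular the quadratic term cannot be dropped, and $\Delta$ does not descend to $\BH_\beta$ in general.

For $d=3$, Theorems \ref{recursion} and \ref{firstorder} give
\[
\int_{M_{3,\pm1}}c_1(2)^2c_0(2)^6=\frac19,\qquad\int_{M_{3,\pm1}}c_1(2)^3c_0(2)^4=\pm\frac1{27}.
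\]
Both can be checked directly. The space $M_{3,-1}$ is the universal cubic, a divisor of class $3\eta+L$ in $\BP^2\times\BP^9$, where $\eta$ is the hyperplane class of $\BP^2$. On it, $c_0(2)=L$ and $c_1(2)=-\eta^2+\frac13\eta L-\frac19L^2$.
\end{ex}

\begin{thebibliography}{99}

\bibitem{BMSY} Y. Bae, D. Maulik, J. Shen, and Q. Yin, \emph{The intrinsic cohomology ring of the universal compactified Jacobian over the moduli space of stable curves}, arXiv:2509.05577.

\bibitem{BLM} A. Bojko, W. Lim, and M. Moreira, \emph{Virasoro constraints for moduli of sheaves and vertex algebras}, Invent. Math. 236 (2024).

\bibitem{Bou} P. Bousseau, \emph{Scattering diagrams, stability conditions, and curve counting on $\BP^2$}, J. Algebraic Geom. 31 (2022).

\bibitem{DHKSV} B. Davison, L. Hennecart, T. Kinjo, O. Schiffmann, and E. Vasserot, \emph{Hecke operators on symplectic surfaces and $\chi$-independence}, arXiv:2607.01355.

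\bibitem{dCM} M. A. de Cataldo and L. Migliorini, \emph{The Hodge theory of algebraic maps}, Ann. Sci. \'Ecole Norm. Sup. 38 (2005).

\bibitem{GP} T. Graber and R. Pandharipande, \emph{Localization of virtual classes}, Invent. Math. 135 (1999).

\bibitem{GHH} M. Gulbrandsen, L. Halle, and K. Hulek, \emph{A relative Hilbert--Mumford criterion}, Manuscripta Math. 148 (2015).

\bibitem{Har} B. Harbourne, \emph{Anticanonical rational surfaces}, Trans. Amer. Math. Soc. 349 (1997).

\bibitem{HMMS} T. Hausel, A. Mellit, A. Minets, and O. Schiffmann, \emph{$P=W$ via $\mathcal H_2$}, arXiv:2209.05429.

\bibitem{HL} D. Huybrechts and M. Lehn, \emph{The geometry of moduli spaces of sheaves}, second edition, Cambridge University Press, 2010.

\bibitem{Joy} D. Joyce, \emph{Enumerative invariants and wall-crossing formulae in abelian categories}, arXiv:2111.04694.

\bibitem{KLMP} Y. Kononov, W. Lim, M. Moreira, and W. Pi, \emph{Cohomology rings of the moduli of one-dimensional sheaves on the projective plane}, arXiv:2403.06277.

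\bibitem{KPS} Y. Kononov, W. Pi, and J. Shen, \emph{Perverse filtrations, Chern filtrations, and refined BPS invariants for local $\BP^2$}, Adv. Math. 433 (2023).

\bibitem{LMP} W. Lim, M. Moreira, and W. Pi, \emph{Cohomological $\chi$-dependence of ring structure for the moduli of one-dimensional sheaves on $\BP^2$}, arXiv:2305.14193.

\bibitem{LMP2} W. Lim, M. Moreira, and W. Pi, \emph{On the Chern filtration for the moduli of bundles on curves}, arXiv:2410.24008.

\bibitem{Mar} E. Markman, \emph{Integral generators for the cohomology ring of moduli spaces of sheaves over Poisson surfaces}, Adv. Math. 208 (2007).

\bibitem{MS} D. Maulik and J. Shen, \emph{Cohomological $\chi$-independence for moduli of one-dimensional sheaves and moduli of Higgs bundles}, Geom. Topol. 27 (2023).

\bibitem{MMSV} A. Mellit, A. Minets, O. Schiffmann, and E. Vasserot, \emph{Coherent sheaves on surfaces, COHAs and deformed $W_{1+\infty}$-algebras}, arXiv:2311.13415.

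\bibitem{Moc} T. Mochizuki, \emph{Donaldson type invariants for algebraic surfaces}, Lecture Notes in Math. 1972, Springer, 2009.

\bibitem{Neg} A. Negu\c{t}, \emph{Shuffle algebras associated to surfaces}, Selecta Math. 25 (2019).

\bibitem{PS} W. Pi and J. Shen, \emph{Generators for the cohomology ring of the moduli of one-dimensional sheaves on $\BP^2$}, Algebr. Geom. 10 (2023).

\bibitem{Sie} B. Siebert, \emph{Virtual fundamental classes, global normal cones and Fulton's canonical classes}, in Frobenius manifolds, Aspects Math. E36, Vieweg, 2004.

\bibitem{Sim} C. Simpson, \emph{Moduli of representations of the fundamental group of a smooth projective variety I}, Publ. Math. IH\'ES 79 (1994).

\bibitem{Tha} M. Thaddeus, \emph{Geometric invariant theory and flips}, J. Amer. Math. Soc. 9 (1996).

\bibitem{Yuan} Y. Yuan, \emph{Sheaves on non-reduced curves in a projective surface}, Sci. China Math. 66 (2023).

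\bibitem{Zhao} L. Zhao, \emph{The $P=C$ conjecture for del Pezzo surfaces}, arXiv:2612.43144.

\end{thebibliography}

\end{document}
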